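\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\p}{\partial}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator*{\mean}{mean}

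\begin{document}

\title[Third-order equations with the Painlev\'e property]
{Third-order equations with the Painlev\'e property\\[+.5em]
---Reduction to order two via Nevanlinna theory\\ and minimal models---}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a third-order algebraic differential equation of any degree, with coefficients algebraic in the independent variable, can be solved by equations of order at most two, linear equations and abelian functions whenever its movable singularities are poles. The proof constructs a space of initial conditions from the reduction and minimal model theorems for foliations by curves, and then shows that no such threefold carries an irreducible flow.
\end{abstract}

\subjclass[2020]{Primary: 34M55. Secondary: 14E30; 32H30; 32M25}
\keywords{Painlev\'e property; Chazy's problem; space of initial conditions; foliations by curves}

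\maketitle
\tableofcontents

\section{Introduction}

The six {\em Painlev\'e equations} came out of a search for new special functions. Painlev\'e asked for all algebraic differential equations, order by order, whose solutions do not branch at points depending on the initial data (\cite{Pa}). In order one this gives only Riccati equations and elliptic functions. In order two new functions appear, the simplest being the solutions of
\begin{equation}
(P_{\rm I})~:~ q''=6q^2+t .
\end{equation}

Much is now known about these functions. Iwaki \cite{Iw} expressed the 2-parameter formal $\tau$-function of $(P_{\rm I})$ as a discrete Fourier transform of the topological recursion partition function of a family of elliptic curves. The two integration constants $\nu,\rho$ belong to the two cycles of the curve. He asked for higher order analogues, and the construction was extended to curves of any genus in \cite{EGMO, MO}. A curve of genus $g$ produces $2g$ integration constants, so the transcendents reached in this way have even order.

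Order three has a different history. Chazy \cite{Ch} and Garnier \cite{Ga} began its classification, and Bureau \cite{Bu} and Cosgrove \cite{Cos} continued it, mainly for equations in which $y'''$ is a polynomial in $y,y',y''$. No new meromorphic transcendent was found. Painlev\'e himself expected none (see \cite[\S4.3]{Con}), but these case-by-case studies cover only a small part of the equations of degree one in $y'''$ (see \cite[\S2]{Cl}). So the following question has remained:
\begin{quote}
Is there a third-order equation with the Painlev\'e property that cannot be reduced to equations of lower order?
\end{quote}

We show that there is none, without any restriction on the degree or the shape of the equation. Let $k$ be the algebraic closure of $\bC(t)$, and consider
\begin{equation}\label{eq:ode}
F(y,y',y'',y''')=0,
\end{equation}
where $F$ is an irreducible polynomial over $k$ that involves $y'''$. Let $\cK=k(y,y',y'',y''')$ be the differential field generated by a generic solution. By the Painlev\'e property we mean that the general solution is meromorphic away from finitely many fixed values of $t$ (Definition \ref{def:PP}).

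\begin{mainthm}[Theorem \ref{thm:main} and Corollary \ref{cor:main}]
If \eqref{eq:ode} has the Painlev\'e property, then at least one of the following holds.
\begin{itemize}
\item[(i)] The general solution is a rational function of its initial data.
\item[(ii)] $\cK$ contains a differential subfield of transcendence degree $1$ or $2$ over $k$.
\item[(iii)] There are a finite extension $\cK'$ of $\cK$, an abelian variety $A$ over $k$, and a point of $A(\cK')\setminus A(k)$ whose abelian integrals of the first kind satisfy inhomogeneous linear differential equations over $k$.
\end{itemize}
In each case the general solution is obtained from $k$ by solving algebraic equations, linear differential equations and differential equations of order at most two, and by substituting into abelian functions.
\end{mainthm}

For example, the Hamiltonian function $h$ of $(P_{\rm I})$ satisfies $h'''+6(h')^2+t=0$. This equation falls under (ii), with the subfield $k(h',h'')$.

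The proof has three steps. We first construct a compact phase space $X$ on which the polar divisor $D$ of the flow is nef. Next, Nevanlinna theory, applied to solutions starting close to $D$, produces a movable curve class $\alpha$ with $\alpha\cdot D=0$ and $\alpha\cdot K_X\le0$. These two steps work in any order. In the third step we show that, on a threefold, these conditions force a factor of the equation or a holomorphic $1$-form on a finite cover. The model for this step is $(P_{\rm I})$, where $D$ is a limit of the elliptic curves of \cite{Iw} but does not move in a pencil. On a surface the obstruction to moving $D$ is dual to the constant function. On a threefold with $D^2\equiv0$ it is dual to a class in $H^1(\cO)$, and this class gives the $1$-form.

We add some comments on earlier work and on the results that we use.

\begin{enumerate}
\item
Spaces of initial conditions for second-order equations are due to Okamoto \cite{Ok}. Sakai \cite{Sa} and Saito--Takebe--Terajima \cite{STT} recovered the Painlev\'e equations from such surfaces. Guillot--Rebelo \cite{GR} classified univalent vector fields on surfaces by birational methods, and Rebelo--Reis \cite{RR} studied their behaviour at infinity in higher dimension.

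\item
The first step rests on two theorems about foliations by curves: McQuillan's minimal model theorem \cite{Mc3}, and reduction of singularities. The latter is due to McQuillan--Panazzolo \cite{MP} in dimension three. We need it in dimension four, and take it from the recent preprint \cite[Theorem C.1]{Ent}. That preprint is used only in the first paragraph of the proof of Proposition \ref{prop:model}.

\item
The equality $\alpha\cdot D=0$ is an analogue, for families of discs, of McQuillan's refined tautological inequality (\cite{Mc1}; see also \cite{GPR}). We prove it through the variational equation.

\item
The third step borrows from the proofs of abundance for threefolds by Miyaoka \cite{Mi} and Kawamata \cite{Ka}. From them we take the use of $c_2$ in Riemann--Roch, the cyclic covers, and the use of Hodge theory on thickenings. The obstruction mentioned above is the class of Ueda \cite{Ue}. In their setting the divisor always moves. In ours it need not, and we must determine the order at which it is obstructed.

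\item
Meromorphy cannot be weakened to single-valuedness. The third-order equation of the modular function $j$ has a single-valued general solution with a movable natural boundary. It satisfies none of (i)--(iii), by the theorem of Freitag--Scanlon \cite{FS}.
\end{enumerate}

In \S\ref{sec:review} we fix definitions and state the two theorems on foliations. In \S\ref{sec:model} we construct $X$ and state the existence of $\alpha$. The Main Theorem is proved in \S\ref{sec:main}, and \S\ref{sec:conclusion} lists open problems. Appendix \ref{app:facts} collects the other results we quote, and Appendix \ref{app:nev} constructs $\alpha$.

\section{Brief review of the Painlev\'e property and of foliations by curves}
\label{sec:review}

\subsection{The Painlev\'e property}

A {\em system of order $n$} is a finitely generated extension $\cK$ of $k$ of transcendence degree $n$, with a derivation $v$ extending $d/dt$. We realize $\cK$ as the function field of the geometric generic fibre of a projective morphism $\cX\to T$. Here $T$ is a smooth complex algebraic curve on which $t$ is a local coordinate. Then $v$ is a rational vector field on $\cX$ with $v(t)=1$, and solutions are local sections tangent to $v$.

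\begin{Def}\label{def:PP}
The system has the {\em Painlev\'e property} if the following holds after finitely many points are removed from $T$. For each disc $\Delta\subset T$ with centre $t_0$, there is a dense Zariski open subset of the fibre $\cX_{t_0}$ such that every solution starting in it extends to a holomorphic section over $\Delta$.
\end{Def}

This does not depend on the birational model, and it persists after a finite base change. For \eqref{eq:ode} it says that $y$ is meromorphic on $\Delta$. By Rothstein's extension theorem (see \cite{Siu}), the solution is then a meromorphic map of $t$ and the initial point jointly.

\subsection{Foliations by curves}

An {\em orbifold} is a smooth separated Deligne--Mumford stack with trivial generic stabilizer. It is {\em projective} if its coarse space is.

Let $\cF$ be a foliation by curves on an orbifold. On a chart it is generated by a vector field $w$ that does not vanish along any divisor. Let $E$ be a prime divisor on a normal birational model of the chart, and let $-a(E)$ be the order of vanishing of $w$ along $E$. The foliation is {\em canonical} if $a(E)\ge0$ for all $E$. It is {\em log canonical} if $a(E)\ge0$ for invariant $E$ and $a(E)\ge-1$ for the others. We recall three facts from \cite[\S I.ii, \S III]{MP}, valid in any dimension.
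\begin{itemize}
\item $\cF$ is log canonical if and only if the linear part of $w$ at each zero is not nilpotent.
\item A log canonical foliation is canonical if and only if every exceptional divisor is invariant.
\item A log canonical foliation becomes canonical after weighted blow-ups of its radial singular loci.
\end{itemize}

We use the reduction theorem and the minimal model theorem in the following forms.

\begin{thm}[{\cite[Theorem C.1]{Ent}}]\label{thm:reduction}
Every foliation by curves on a complex projective variety is birational to a log canonical foliation on a proper orbifold.
\end{thm}

\begin{thm}[\cite{Mc3}]\label{thm:McQ}
Let $\cF$ be a canonical foliation by curves on a projective orbifold, and suppose that its general leaf is not a rational curve. Then finitely many contractions and flips lead to a canonical foliation on a projective orbifold whose canonical bundle $K_\cF$ is nef.
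\end{thm}

\section{A space of initial conditions and its growth class}
\label{sec:model}

In this section $(\cK,v)$ is a system of any order $n$ with the Painlev\'e property.

\subsection{Construction of the space}

\begin{prop}\label{prop:model}
After replacing $T$ by an open subset of a finite cover, we can choose $\cX$ to be an orbifold, smooth and proper over $T$, with coarse space projective over $T$, so that the following hold for the polar divisor $\cD$ of $v$.
\begin{itemize}
\item[(a)] $\cD$ is nef on every fibre.
\item[(b)] The foliation defined by $v$ is canonical.
\item[(c)] The support of $\cD$ is invariant and has normal crossings relative to $T$.
\end{itemize}
\end{prop}

\begin{proof}
By a base change we assume that the completion $\overline T$ has positive genus, so that the general leaf is not rational. Apply Theorem \ref{thm:reduction}. The resulting orbifold may be taken projective. Indeed, an ideal given by Chow's lemma can be principalized by weighted blow-ups that preserve log canonicity (\cite{ABTW, BS}).

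Blow up the radial loci to make the foliation canonical. Then divide each chart by the subgroup generated by reflections. This preserves log canonicity (\cite[Lemma 2.2]{BS}) and the invariance of exceptional divisors, so the foliation stays canonical. Now apply Theorem \ref{thm:McQ}, which extracts no divisor. We obtain a canonical model with $K_\cF$ nef and with no stabilizers in codimension one. Its coarse space has rational singularities, so the map to $\overline T$ is a morphism. Over a suitable open set $T$, the divisor $\cD$ represents $K_\cF$. This gives (a) and (b).

Let $f$ be a local equation of $\cD$, so that $w=fv$ generates the foliation and $w(t)=f$. Suppose that a component of multiplicity $d$ is not invariant. At its general point there are coordinates with $w=\p/\p x_1$ and $f=x_1^d\cdot(\text{unit})$. Along the leaves, $t-\text{const}=x_1^{d+1}\cdot(\text{unit})$. Thus an open set of solutions has a movable branch point, which is excluded. So $\cD$ is invariant.

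Finally we apply functorial embedded resolution to $\Supp\cD$. The local flows of $w$ preserve this divisor, so $w$ lifts holomorphically (\cite[Chapter 3]{Ko}). By (b) the lift vanishes along no divisor. Hence the new polar divisor is the pull-back of $\cD$, and (a), (b) persist. Shrinking $T$ gives (c).
\end{proof}

We keep the notation $f$ and $w=fv$. Let $X$ be the coarse space of the geometric generic fibre. It is a projective variety over $k$ with quotient singularities. Let $D$ be the nef effective $\bQ$-divisor on $X$ whose pull-back is $\cD$.

\subsection{Solutions avoid the polar divisor}

\begin{lem}\label{lem:avoid}
For any disc $\Delta\subset T$ with centre $t_0$, almost every solution starting in $\cX_{t_0}$ avoids $\cD$ over $\Delta$.
\end{lem}

\begin{proof}
Let $\varphi(t,z)$ be the solution with initial point $z$. Its indeterminacy locus has codimension at least two, so it projects to a set of $z$ of measure zero. It remains to exclude a hypersurface $t=t_1(z)$ that is mapped into $\cD$.

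Near a general point of such a hypersurface, put $t-t_1(z)=s^e$ with $e$ sufficiently divisible. Then $\varphi$ lifts to a holomorphic map $\psi(s,z)$ into a chart, of generically maximal rank. The pull-back of $w$ is $s^a\cdot(\text{unit})\cdot\p_s$ for some integer $a$. The curves $s\mapsto\psi(s,z)$ meet the invariant divisor $\cD$ and are not contained in it, so $w$ vanishes at $\psi(0,z)$. Hence $w$ preserves the maximal ideal of this point. Applying $w$ to an element of that ideal of least order in $s$, we get $a\ge1$.

If the Zariski closure of $\psi(\{s=0\})$ has codimension at least two, blow it up and lift $\psi$ near a general point of $\{s=0\}$. This lowers the order of the Jacobian of $\psi$ along $s=0$. So after finitely many steps the closure is a divisor $E$, and $\ord_{s=0}$ restricts to a positive multiple of $\ord_E$. As $a\ge1$, the field $w$ vanishes along $E$. This contradicts (b).
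\end{proof}

\begin{cor}\label{cor:polar}
If $S$ is a prime divisor on a model of $\cK$ and $\ord_S D>0$, then $v$ has a pole along $S$.
\end{cor}

\begin{proof}
Suppose that $v$ is regular along $S$. If $v$ is transverse to $S$, an open set of solutions meets $\cD$, contrary to Lemma \ref{lem:avoid}. If $v$ is tangent to $S$, it is also regular along a divisor $E$ over a chart lying above $S$. Then $w=fv$ vanishes along $E$, contrary to (b).
\end{proof}

\subsection{The growth class}

The following theorem carries the remaining analytic information.

\begin{thm}\label{thm:alpha}
If $D\ne0$, there is a non-zero class $\alpha\in N_1(X)_\bR$ such that
\begin{equation}\label{eq:alpha}
\alpha\cdot E\ge0\ \text{ for every effective divisor }E,\qquad
\alpha\cdot D=0,\qquad \alpha\cdot K_X\le0 .
\end{equation}
In particular, $D$ is not big.
\end{thm}

The proof is given in Appendix \ref{app:nev}.

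\section{Main results: reduction of third-order systems}
\label{sec:main}

\subsection{Statement of the main results}

\begin{thm}\label{thm:main}
Every system $(\cK,v)$ of order three with the Painlev\'e property satisfies one of the conditions {\rm(i), (ii), (iii)} of the Introduction.
\end{thm}

\begin{cor}\label{cor:main}
The general solution of such a system is obtained from $k$ by solving algebraic equations, linear differential equations and differential equations of order at most two, and by substituting into abelian functions.
\end{cor}

\begin{proof}
In case (i) this is the theorem of Painlev\'e and Umemura \cite{Um}. In case (ii), let $L$ be the subfield. Every element of $L$ satisfies an equation of order at most two over $k$, and so does every element of $\cK$ over $L$. In case (iii), the coordinates of the point are abelian functions of solutions of linear equations. Over the differential field that they generate, $\cK'$ has transcendence degree at most two.
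\end{proof}

We turn to the proof of the theorem. If $D=0$, the flow of $v$ gives biholomorphisms between the projective fibres. They are algebraic, so (i) holds. From now on we assume that
\begin{equation}\label{eq:standing}
D\neq0,\ \text{ and neither (ii) nor (iii) holds,}
\end{equation}
and we derive a contradiction.

All varieties below are over $k$. Since $k\simeq\bC$ as a field, results of complex geometry apply to them. We write $\nu(N)$ for the numerical dimension of a nef divisor $N$. By Theorem \ref{thm:alpha}, $\nu(D)$ is $1$ or $2$. The labels (A1)--(A7) refer to Appendix \ref{app:facts}.

\subsection{Null divisors}

A prime divisor $E$ of $\cK$ is called {\em null} if it is exceptional over $X$, or if it lies on $X$ and $\alpha\cdot E=0$. Every pole of $v$ is null.

A $\bQ$-factorial projective model $Y$ of $\cK$ is called {\em admissible} if every non-null divisor appears on it. For a divisor $G$ on such a model, let $\alpha\cdot G$ be the degree of its birational transform on $X$. This equals $\alpha\cdot p_*q^*G$ for a common resolution $X\xleftarrow{p}W\xrightarrow{q}Y$. So $\alpha$ defines a non-zero class in $N_1(Y)_\bR$, compatible with pull-backs. It is non-negative on effective divisors and positive on big ones, and $\alpha\cdot K_Y=\alpha\cdot K_X$. We call $G$ null if $\alpha\cdot G=0$, and we use the same letter for a divisor and its pull-backs.

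\begin{lem}\label{lem:functions}
An element of a finite extension of $\cK$ whose poles lie over null divisors belongs to $k$. In particular, $h^0(Y,G)\le1$ for a null divisor $G$ on an admissible model $Y$.
\end{lem}

\begin{proof}
Let $L\subset\cK$ be the set of functions with only null poles. Since $\alpha\cdot\dv g=0$, the zeros of a non-zero $g\in L$ are null too. So $L$ is a field. It is stable under $v$, because the poles of $v$ are null. Three algebraically independent elements of $L$ would give a big null divisor. Hence $L=k$ by \eqref{eq:standing}. For a finite extension, apply this to the coefficients of the minimal polynomial.
\end{proof}

\begin{lem}\label{lem:irregularity}
Let $\cK'$ be a finite extension of $\cK$ ramified only over null divisors, and let $W'$ be a smooth projective model of it. Then $H^1(W',\cO)=0$.
\end{lem}

\begin{proof}
Otherwise the Albanese map is a point $a\in A(\cK')\setminus A(k)$. Let $\omega$ be an invariant $1$-form on $A$, and let $\mathcal L\in k[d/dt]$ be a non-zero operator annihilating its periods. By (A7), the function $g=\mathcal L(v)\int_0^a\omega$ belongs to $\cK'$. It is regular wherever $v$ is, and the poles of $v$ on $W'$ lie over null divisors. So $g\in k$ by Lemma \ref{lem:functions}. This is (iii).
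\end{proof}

Let $W_0\to X$ be the resolution induced by the functorial resolution of the coarse space of $\cX$. Regular vector fields lift to it, so $v$ is regular on $W_0\setminus\Supp D$.

\begin{lem}\label{lem:mmp}
Let $W$ be a smooth projective model dominating $W_0$, and let $B$ be a reduced null divisor on it with simple normal crossings, possibly zero. Let $N$ be a null $\bQ$-divisor such that $N-D$ is nef. Then there is a $(K_W+B)$-minimal model program, trivial on $N$ and on $D$, which ends with an admissible dlt pair $(Y,B)$ such that $K_Y+B+mN$ is nef for $m\gg0$. Moreover $\alpha\cdot K_X=0$.
\end{lem}

\begin{proof}
Let $rN$ be Cartier and $m>6r$. By (A1), a $(K+B+mN)$-negative extremal ray is $N$-trivial, hence also $D$-trivial, and these divisors descend through its contraction or flip. So we can run the program on such rays. It ends with $K+B+mN$ nef or with a $D$-trivial Mori fibre space.

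First take $W=W_0$, $B=0$, $N=D$, and suppose that we reach a Mori fibre space $Y\to Z$. Then $D$ is vertical over $Z$, so $\dim Z$ is $1$ or $2$, and $v$ has no horizontal pole. For $g\in k(Z)$ the function $v(g)$ is therefore regular on the generic fibre, and so lies in $k(Z)$. This is (ii). Hence $K_{W_0}+mD$ is pseudo-effective for $m\gg0$. It follows that $K_W+B+mN$ is pseudo-effective in general, and no Mori fibre space occurs.

On a common resolution write $K_W+B=K_Y+B+E$. Here $E\ge0$ contains all the contracted divisors in its support. Then
\[
0\ge\alpha\cdot(K_W+B+mN)=\alpha\cdot(K_Y+B+mN)+\alpha\cdot E ,
\]
and both terms on the right are non-negative. So they vanish, and $Y$ is admissible.
\end{proof}

\begin{lem}\label{lem:square}
If $N$ is a nef null divisor with $\nu(N)=2$ on an admissible model, then $N^2$ is a positive multiple of $\alpha$.
\end{lem}

\begin{proof}
Suppose $G\cdot N^2>0$, and write $G=A_1-A_2$ with $A_i$ ample. Then
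\[
(mN+A_1)^3-3(mN+A_1)^2\cdot A_2=3m^2\,G\cdot N^2+O(m).
\]
So $mN+G$ is big for large $m$ by (A2), and $\alpha\cdot G>0$. Thus the open half-space defined by $N^2$ is contained in the one defined by $\alpha$.
\end{proof}

\subsection{Null divisors of numerical dimension two}

\begin{prop}\label{prop:two}
Let $W$ and $N$ be as in Lemma \ref{lem:mmp}. Suppose that $\nu(N)=2$, and that $N$ is $\bQ$-linearly equivalent to a combination of $K_W$ and null prime divisors. Then there is a prime divisor $S$ of $\cK$ with $\ord_SD>0$ for which the restriction $M$ of $N$ to a smooth model $\tilde S$ of $S$ has the following properties.
\begin{itemize}
\item[(a)] $M$ is nef, $M\not\equiv0$, and $M^2=M\cdot K_{\tilde S}=0$.
\item[(b)] $\kappa(M)\le0$.
\item[(c)] Only countably many curves $C\subset\tilde S$ satisfy $M\cdot C=0$.
\end{itemize}
Moreover, $S$ appears as a divisor on every model from which $N$ is pulled back.
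\end{prop}

\begin{proof}
Apply Lemma \ref{lem:mmp} with $B=0$. The result is a terminal threefold, so its singularities are isolated. On it, $N^2$ and $(K+mN)^2$ are multiples of $\alpha$ for all large $m$, and hence so is $K\cdot N$. Let $Y$ be a resolution that is an isomorphism over the smooth locus. The exceptional divisors map to points, so on $Y$ we still have
\begin{equation}\label{eq:prop-alpha}
N^2\in\bR_{>0}\,\alpha,\qquad K_Y\cdot N\in\bR\,\alpha .
\end{equation}
Below, $l$ runs over the positive integers for which $lN$ is Cartier.

\smallskip\noindent{\em Step 1: Riemann--Roch.}
For a null integral divisor $G$, \eqref{eq:prop-alpha} gives
\begin{equation}\label{eq:RR}
\chi(Y,lN+G)=l\Bigl(\frac{N\cdot G^2}{2}+\frac{N\cdot c_2(Y)}{12}\Bigr)+O(1).
\end{equation}
We claim that $h^2(Y,lN+G)=O(1)$. By Fujita's vanishing theorem there is a smooth very ample $H$ with $H^2(Y,lN+G+H)=0$ for all $l$. So it suffices to bound $h^1(H,lN+G')$, where $G'=(G+H)|_H$.

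The divisor $N|_H$ is nef and big, and the curves on which it has degree zero form a negative definite configuration. Choose an effective $C$ supported on them such that $G'-C-K_H$ has positive degree on each of them. Then $lN+G'-C-K_H$ is ample for large $l$, so $h^1(H,lN+G')\le h^1(C,lN+G')$. This is bounded, as $N|_C\equiv0$.

Since also $h^0\le1$, the left side of \eqref{eq:RR} is bounded above. Taking $G=0$ gives $N\cdot c_2(Y)\le0$.

\smallskip\noindent{\em Step 2: $T_Y$ is $\alpha$-semistable.}
Its slope is zero. Suppose that it is unstable, and let $\cG$ be the maximal destabilizing subsheaf. By (A3), $\cG$ is a foliation with algebraic leaves. The bracket with $v$ preserves $k$-linear derivations. It induces an $\cO_Y$-linear map $\cG\to(T_Y/\cG)\otimes\cO(P)$, where $P$ is supported on the poles of $v$. As $P$ is null, comparison of slopes shows that this map is zero. Hence the field of first integrals of $\cG$ is stable under $v$. This is (ii).

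\smallskip\noindent{\em Step 3: equality in Bogomolov's inequality.}
By (A4) and Step 2 we have $N\cdot c_2(Y)\ge0$. Thus $N\cdot c_2(Y)=N\cdot\ch_2(T_Y)=0$.

The Hodge index theorem on $H$ gives $N\cdot D\cdot H>0$. Choose a component $S$ of $D$ on $Y$ with $N\cdot S\not\equiv0$, and put
\[
V=\ker\bigl(T_Y\to\cO_S(S)\bigr).
\]
This subsheaf has rank three and slope zero, so it is semistable. The cokernel of the map defines an effective $1$-cycle $Z$ whose support contains every curve along which $S$ is singular. We have $c_1(V)=-K_Y-S$ and $\ch_2(V)=\ch_2(T_Y)-S^2/2+Z$. Therefore (A4) gives
\[
0\le\bigl(c_1(V)^2-6\ch_2(V)\bigr)\cdot N=4\,S^2\cdot N-6\,Z\cdot N .
\]
On the other hand $S\cdot N^2=0$. By (A2), this implies $S^2\cdot N\le0$, with equality only if $S\cdot N$ is a multiple of $N^2$. We conclude that
\begin{equation}\label{eq:SN}
Z\cdot N=0,\qquad N\cdot S\cdot E=0\ \text{ for every null divisor }E .
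\end{equation}
Let $\tilde S\to S$ be a resolution, isomorphic over the smooth locus. All curves lying over the singular locus are $M$-trivial. So $M\cdot K_{\tilde S}=N\cdot(K_Y+S)\cdot S=0$, which proves (a).

By \eqref{eq:RR} with $G=-S$, the number $\chi(Y,lN-S)$ is bounded. By Step 1, so is $h^1(Y,lN-S)$, and hence so is $h^0(S,lN)$. The direct image of $\cO_{\tilde S}$ differs from $\cO_S$ by a sheaf supported on points and $N$-trivial curves. Thus $h^0(\tilde S,lM)$ is bounded, which proves (b).

\smallskip\noindent{\em Step 4: proof of {\rm(c)}.}
If (c) fails, there is an algebraic family of $M$-trivial curves. By the Hodge index theorem they have square zero. So they define a fibration of $\tilde S$ whose general fibre $\Gamma$ is numerically proportional to $M$, and $\Gamma$ is elliptic by (a). By \eqref{eq:SN}, $\Gamma$ lies in the smooth locus of $S$, avoids any given null prime divisor other than $S$, and satisfies $S\cdot\Gamma=0$.

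By Corollary \ref{cor:polar}, $v$ has a pole of some order $d\ge1$ along $S$. Near $\Gamma$ it is a section of $\mathcal E(dS)$, where $\mathcal E$ is the tangent bundle of the total space, an extension of $\cO_Y$ by $T_Y$. This section is not identically zero on $\Gamma$. The bundle $\mathcal E|_\Gamma$ has a filtration with quotients $\cO,\cO,\cO(S),\cO$. So one of the degree zero bundles $\cO_\Gamma(dS)$, $\cO_\Gamma((d+1)S)$ is trivial. By adjunction $K_Y|_\Gamma=-S|_\Gamma$.

The hypothesis on $N$ now shows that a fixed multiple of $M$ is trivial on the general fibre. By Zariski's lemma, $M$ is $\bQ$-linearly the pull-back of a divisor of positive degree. This contradicts (b).

Finally, if $S$ were contracted on a model from which $N$ is pulled back, then $M$ would come from a curve or a point. This contradicts (c).
\end{proof}

\subsection{The case $\nu(D)=2$}

\begin{prop}\label{prop:nu2}
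Under \eqref{eq:standing} we have $\nu(D)\ne2$.
\end{prop}

Suppose $\nu(D)=2$, and apply Proposition \ref{prop:two} to $N=D$. The resulting divisor is a component of $D$ on $X$. Let $\cS$ be the normalization of the corresponding component of $\cD$ over $k$, and let $S$ now denote its coarse space. Then $M=\cO(\cD)|_\cS$. We show that the flow on $\cS$ is incompatible with properties (a)--(c).

\subsubsection{The leading part of the flow}

Since $w(t)=f$, the restriction $w_\cS$ of $w$ is $k$-linear. It is a section of $T_\cS\otimes M$. The function $c=w(f)/f$ is regular on each chart. The derivation $v$ induces a derivation $\nabla\colon M^j\to M^{j+1}$, given in the local frames $f^{-j}$ by
\[
\nabla\sigma=w_\cS(\sigma)-jc\,\sigma .
\]
Call a point of $\cS$ {\em degenerate} if $w_\cS$ vanishes there with nilpotent linear part.

\begin{lem}\label{lem:degenerate}
\begin{itemize}
\item[(1)] At a degenerate point $y$ we have $c(y)\ne0$.
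\item[(2)] A non-zero section $\sigma$ of $M^j$, $j\ge1$, vanishes at no degenerate point.
\item[(3)] Let $\mu$ be a divisorial valuation on a finite extension of the function field of a chart of $\cS$. Suppose that $\mu(w_\cS\, g)\ge\mu(g)+\delta$ for all $g$, where $\delta>0$. Then every point of the centre of $\mu$ is degenerate.
\end{itemize}
\end{lem}

\begin{proof}
Let $y$ be degenerate, and suppose that $w_\cS\, g=hg$ with $g\ne0$ and $h$ regular at $y$. The leading form of $g$ is an eigenvector of a nilpotent operator, so $h(y)=0$.

(1) Write $f=\prod x_i^{d_i}$ with $\cS=\{x_1=0\}$. By the remark just made, $c(y)=d_1\cdot(w(x_1)/x_1)(y)$. If this vanished, all eigenvalues of $w$ at $y$ would be zero, contrary to Proposition \ref{prop:model}(b).

(2) Each $H^0(M^i)$ has dimension at most one. So $(\nabla\sigma)^j$ is a constant multiple of $\sigma^{j+1}$. Hence $\lambda=\nabla\sigma/\sigma$ is regular and vanishes wherever $\sigma$ does. Now $w_\cS\,\sigma=(\lambda+jc)\sigma$. At a degenerate zero of $\sigma$ we would get $c=0$, contrary to (1).

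(3) Let $y$ be a closed point of the centre. Clearly $w_\cS(y)=0$. For large $i$ we have $w_\cS^{\,i}(\mathfrak m_y)\subset\{\mu\ge i\delta\}\subset\mathfrak m_y^2$, by Chevalley's lemma.
\end{proof}

If $w_\cS$ were zero, $c$ would be a nowhere vanishing section of $M$, by (1). As $M\not\equiv0$, the field $w_\cS$ is non-zero and defines a foliation $\cG$ on $S$.

On a normal model $S'$ of a finite extension of $k(S)$ on which $M$ is defined, let $Z_{S'}$ be the $\bQ$-divisor of $w_\cS$, regarded as a section of $T_\cG\otimes M$. Thus
\begin{equation}\label{eq:MKZ}
M\sim_\bQ K_\cG+Z_{S'} .
\end{equation}
On $S$ itself this divisor is effective. Indeed, suppose that $w_\cS$ vanishes to order $i$ along a curve in a chart, with ramification index $e$ over $S$. The coefficient in $Z_S$ is $i/e$ if the curve is invariant, and $1+(i-1)/e$ otherwise.

A derivation that is logarithmic along a divisor stays so in finite extensions. So Lemma \ref{lem:degenerate}(3) applies to $\ord_C$ whenever the coefficient of the curve $C$ in $Z_{S'}$ is
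\begin{equation}\label{eq:large}
>0\ \text{ with $C$ invariant},\qquad\text{or}\qquad >1\ \text{ with $C$ not invariant}.
\end{equation}

We choose $\tilde S\to S$ so that $\cG$ has reduced singularities. Since $Z_S\ge0$ and $M$ is pulled back from $S$, we have on $\tilde S$
\begin{equation}\label{eq:KGM}
K_\cG\cdot M=-Z_S\cdot M\le0,\qquad \kappa(K_\cG)\le\kappa(M)\le0 .
\end{equation}

\subsubsection{Non-rational leaves}

Suppose that $K_\cG$ is pseudo-effective, with Zariski decomposition $P+N_\cG$. By \eqref{eq:KGM}, $P\cdot M=N_\cG\cdot M=0$. If $P\not\equiv0$, then $P$ is numerically proportional to $M$, and (A5) gives $K_{\tilde S}\cdot M>0$. This contradicts (a).

So $P\equiv0$. By (A5), there is a section $\tau$ of some $jK_\cG$ with divisor $jN_\cG$. Contract $\Supp N_\cG$. The divisor $M$ descends, as it is trivial on the contracted curves. Extracting a $j$-th root of $\tau$ gives a normal projective surface $S'$ on which $\cG$ is generated by a global vector field $\zeta$ with no zeros in codimension one.

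Put $\sigma=\tau(w_\cS^{\otimes j})\in H^0(M^j)$. Then $\dv\sigma=jZ_{S'}$. This divisor is non-zero, and its components are $M$-trivial because $M^2=0$. They are invariant, since otherwise the flow of $\zeta$ would move them, contrary to (c). By \eqref{eq:large} and Lemma \ref{lem:degenerate}(3), $\sigma$ vanishes at a degenerate point. This contradicts Lemma \ref{lem:degenerate}(2).

\subsubsection{Rational leaves}

By (A5), it remains to treat the case where $\cG$ is a fibration by rational curves. Semistable reduction gives a smooth surface $S'\to C$ with reduced fibres. It is generically finite over $\tilde S$ and ramified only along invariant or contracted curves. Hence $K_{S'/C}\cdot M$ is a positive multiple of $-Z_S\cdot M$, and is at most zero. Let $R$ be a fibre and put $a=M\cdot R$. By (c), $a>0$.

A reduced singular fibre contains at least two $(-1)$-curves, so one of them has $M$-degree at most $a/2$. Contracting such curves repeatedly, we reach a $\bP^1$-bundle $S''\to C$. Let $\xi=-K_{S''/C}/2$, so that $\xi^2=0$ and $\xi\cdot R=1$. Let $e_i$ be the total exceptional classes. Then
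\[
M\equiv a\xi+bR-\sum m_ie_i,\qquad 0\le m_i\le a/2 .
\]
From $M^2=0$ we get $2ab=\sum m_i^2$, and therefore
\[
0\ge K_{S'/C}\cdot M=-2b+\sum m_i=\sum m_i\Bigl(1-\frac{m_i}{a}\Bigr).
\]
So all $m_i$ vanish. Thus $M\equiv a\xi$ comes from $S''$, and $Z_S\cdot M=0$. In particular, $Z_{S''}$ is supported on $M$-trivial curves.

The $M$-trivial curves on $S''$ are numerical multiples of $\xi$. So they are horizontal and pairwise disjoint, and this remains true after base change. Three disjoint sections would make $S''$ a product, contrary to (c). After a base change we may therefore assume that the $M$-trivial curves are one section $C_1$, or two sections $C_1,C_2$. Then \eqref{eq:MKZ} reads
\begin{equation}\label{eq:z1z2}
M\sim_\bQ K_{S''/C}+z_1C_1+z_2C_2,\qquad z_1+z_2=2+a ,
\end{equation}
with $z_2=0$ if $C_2$ is absent. We may assume $z_1>1$. By \eqref{eq:large} and Lemma \ref{lem:degenerate}, $c$ has order zero along $C_1$.

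Since $M\equiv aC_1$, some $M^j$ has a rational section $\sigma$ on $S''$ whose divisor is $jaC_1$ plus a combination of fibres. Consider the rational section
\[
\lambda=\nabla\sigma/\sigma=w_\cS(\sigma)/\sigma-jc
\]
of $M$. It has no pole along a fibre, because $w_\cS$ is logarithmic there. It has no pole along a horizontal curve other than $C_1,C_2$, because such a curve is unramified over a curve of $S$ and $\sigma$ is a unit on it. Along $C_1$ the first term vanishes, since $z_1>1$, so $\lambda$ has order zero there.

Now $\dv\lambda\cdot M=0$, so $\dv\lambda$ contains no curve of positive $M$-degree. Hence $C_2$ exists and $M\sim_\bQ aC_2$. As $K_{S''/C}\sim-C_1-C_2$, formula \eqref{eq:z1z2} gives
\[
(z_1-1)\,C_1\sim_\bQ(z_1-1)\,C_2 .
\]
So a multiple of $C_1$ moves in a pencil, contrary to (c). This proves Proposition \ref{prop:nu2}. \qed

\subsection{The case $\nu(D)=1$}

\begin{prop}\label{prop:nu1}
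Under \eqref{eq:standing} we have $\nu(D)\ne1$.
\end{prop}

\subsubsection{A volume form}

Suppose $\nu(D)=1$. Apply Lemma \ref{lem:mmp} on a log resolution, with $B=\Supp D$ and $N=D$. We obtain a dlt pair $(Y,B)$. For large $m$, the divisor $N'=K_Y+B+mD$ is null and $N'-D$ is nef.

Suppose that $\nu(N')=2$. Proposition \ref{prop:two}, applied to $N'$, gives a component $S$ of $B$ on $Y$. Since $D$ is nef and $D^2\equiv0$, we have $D|_S\equiv0$. So by adjunction $M$ is numerically the log canonical divisor of a log canonical surface pair. That divisor is semiample by (A1), and it has square zero. This contradicts (c).

Hence $\nu(N')=1$, and $N'$ is numerically proportional to $D$ by the Hodge index theorem. As $H^1(Y,\cO)=0$ by Lemma \ref{lem:irregularity}, we get $K_Y+B\sim_\bQ-\mu D$ for some $\mu\in\bQ$. Here $\mu\ge0$, since otherwise $D$ would be semiample by (A1), contrary to Lemma \ref{lem:functions}.

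Take the cyclic cover defined by this $\bQ$-linear equivalence. It is unramified in codimension one outside $B$. Then take a $\bQ$-factorial dlt modification, and keep the notation $(Y,B)$, $D$ for the result. We have $B=\Supp D$, and there is a rational $3$-form $\Omega$ with
\begin{equation}\label{eq:Omega}
\dv\Omega+B=-\mu D,\qquad\mu\ge0 .
\end{equation}
By Lemmas \ref{lem:functions} and \ref{lem:irregularity},
\begin{equation}\label{eq:vanish}
H^0(Y\setminus B,\cO)=k,\qquad H^1(Y,\cO)=0 .
\end{equation}
From here on we identify $k$ with $\bC$.

\subsubsection{Cohomology of the boundary}

\begin{lem}\label{lem:H1B}
$H^1(B,\cO_B)=0$.
\end{lem}

\begin{proof}
Let $g\colon W\to Y$ be a log resolution, and let $\Sigma=\lceil\epsilon g^*D\rceil$ be the reduced preimage of $B$, where $\epsilon>0$ is small. By Deligne's theorem \cite{De}, the composite
\[
H^1(W,K_W+\Sigma)\to H^1(W\setminus\Sigma,K_W)\to H^4(W\setminus\Sigma,\bC)
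\]
is injective. The pair $(Y,B)$ is log canonical, and klt outside $B$. Together with relative Kawamata--Viehweg vanishing, this gives $Rg_*\cO(K_W+\Sigma)=\cO(K_Y+B)$. So the map $H^1(Y,K_Y+B)\to H^1(Y\setminus B,K_Y)$ is injective.

By \eqref{eq:Omega} we have $\cO(K_Y+B)\subset\cO_Y\cdot\Omega$, so this map factors through $H^1(Y,\cO)=0$. Hence $H^1(Y,K_Y+B)=0$. The sheaf $\cO(-B)$ is Cohen--Macaulay, and Serre duality gives $H^2(Y,\cO(-B))=0$. The lemma follows from \eqref{eq:vanish}.
\end{proof}

\subsubsection{The order of the obstruction}

We now work near one connected component of $B$, still denoted by $B$. By Lemma \ref{lem:H1B}, numerically trivial line bundles on $B$ are torsion. Choose $e$ such that $eD$ is Cartier and $\cO_B(eD)$ is trivial. Let $n$ be a common multiple of the multiplicities of $eD$, and let $U$ be an analytic neighbourhood that retracts to $B$. Comparing the Kummer sequences of $U$ and $B$, we find an $n$-th root of $\cO_U(eD)$ that is trivial on $B$.

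Let $\pi\colon\tilde U\to U$ be a connected component of the associated normalized cyclic cover, and let $G$ be its Galois group. We may assume that $\pi^{-1}(B)$ is connected. Then $\pi^*(eD)=nF$, where $F$ is a reduced Cartier divisor and $\cO_F(F)\simeq\cO_F$. We have $K_{\tilde U}+F=\pi^*(K_Y+B)$. So $(\tilde U,F)$ is log canonical, $\tilde U$ is klt, and
\[
\dv\pi^*\Omega=-(m+1)F
\]
for an integer $m\ge0$. Thus $F$ is a projective Gorenstein semi-log canonical surface with $\omega_F\simeq\cO_F$. The cup product $H^1(\cO_F)\times H^1(\cO_F)\to H^2(\cO_F)\simeq\bC$ is a perfect pairing. By (A6), every class in $H^1(\cO_F)$ comes from $H^1(F,\bC)$. It therefore extends to $H^1(\tilde U,\cO)$ when $U$ is small.

Put $I=\cO(-F)$, and let $\varepsilon_0$ generate $H^0(I/I^2)$. Let $r\ge1$ be the largest integer such that $\varepsilon_0$ lifts to some $\varepsilon\in H^0(I/I^{r+1})$. By averaging, lifts can be taken to be eigenvectors of $G$.

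The integer $r$ is finite. Otherwise the negative powers of the lifts would give infinitely many linearly independent $G$-invariant polar parts along $F$. They descend to $Y$, and since $H^1(Y,\cO)=0$ they are polar parts of rational functions. This contradicts \eqref{eq:vanish}.

Local lifts $\varepsilon_i$ of $\varepsilon$ satisfy $\varepsilon_i/\varepsilon_{i'}\equiv1+\varepsilon_0^r\ell_{ii'}$ modulo $I^{r+1}$. The class $\ell=[\ell_{ii'}]\in H^1(\cO_F)$ is non-zero by the choice of $r$, and
\begin{equation}\label{eq:invariant}
\varepsilon_0^r\ell\in H^1(I^r/I^{r+1})\quad\text{is $G$-invariant.}
\end{equation}

\begin{lem}\label{lem:rm}
$r=m$.
\end{lem}

\begin{proof}
Choose $\eta\in H^1(\tilde U,\cO)$ with $\ell\cup\eta\ne0$ on $F$. For an integer $j$ consider
\[
0\to I^{j+r}/I^{j+r+1}\to I^j/I^{j+r+1}\to I^j/I^{j+r}\to0 .
\]
Up to sign, the coboundary of $\varepsilon^j$ is $j\varepsilon_0^{j+r}\ell$. Hence the coboundary of $\varepsilon^j\eta$ is $j\varepsilon_0^{j+r}\ell\cup\eta$. For $j\ne0$ this class generates $H^2$ of the first term, so the map
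\begin{equation}\label{eq:zero-map}
H^2(I^{j+r}/I^{j+r+1})\to H^2(I^j/I^{j+r+1})
\end{equation}
is zero.

Now take $j=m-r$. Multiplication by $\pi^*\Omega$ identifies \eqref{eq:zero-map} with the natural map $H^2(\omega_F)\to H^2(\omega_{(r+1)F})$. It is dual to the restriction $H^0(\cO_{(r+1)F})\to H^0(\cO_F)$, which is not zero. Hence $j=0$.
\end{proof}

\subsubsection{Completion of the proof}

The form $\pi^*\Omega$ is $G$-invariant and identifies $I^m/I^{m+1}$ with $\omega_F$. By \eqref{eq:invariant} and Lemma \ref{lem:rm}, we get $H^1(F,\omega_F)^G\ne0$. By duality,
\[
H^1(B,\cO_B)=H^1(F,\cO_F)^G\ne0 .
\]
This contradicts Lemma \ref{lem:H1B} and proves Proposition \ref{prop:nu1}.

Since $\nu(D)$ is $1$ or $2$, Propositions \ref{prop:nu2} and \ref{prop:nu1} show that \eqref{eq:standing} is impossible. Theorem \ref{thm:main} is proved. \qed

\section{Conclusion and open problems}
\label{sec:conclusion}

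We have shown that third-order equations with algebraic coefficients and meromorphic general solution reduce to order at most two and to classical functions. We have not classified the second-order equations that can occur in the reduction. Several other questions remain.

\begin{enumerate}
\item
Proposition \ref{prop:model} and Theorem \ref{thm:alpha} hold in every order. We expect that a system with the Painlev\'e property that admits no reduction has even order and, on a finite cover, an invariant symplectic form. This would account for the pairs of parameters in \cite{EGMO, Iw, MO}.

\item
The classical lists allow coefficients that are only analytic in $t$. To include them one needs Theorems \ref{thm:reduction} and \ref{thm:McQ} over a general differential field.

\item
Equations with movable natural boundaries or essential singularities are outside our hypothesis. Are Schwarzian equations of automorphic functions the only further source of single-valued transcendents of order three?

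\item
In \cite{Iw}, continuation of the wave function along the $B$-cycle shifts the action $\nu$ by $\hbar$. This shift should correspond to the obstruction class $\ell$ of \S\ref{sec:main}. A precise comparison might attach a spectral curve to a space of initial conditions without using a Lax pair.
\end{enumerate}

\appendix

\section{Results quoted from algebraic geometry}
\label{app:facts}

\begin{itemize}
\item[(A1)]
For a projective $\bQ$-factorial dlt pair $(Y,B)$ of dimension three, the minimal model program exists and terminates. Each negative extremal ray contains a curve $C$ with $-(K_Y+B)\cdot C\le6$, and Cartier divisors trivial on the ray descend to Cartier divisors. Log canonical pairs have $\bQ$-factorial dlt modifications. In dimension at most three, a nef log canonical divisor of a projective log canonical pair is semiample. See \cite{KMM, K+, KM}.

\item[(A2)]
For a nef class $N$ on a projective threefold, the form $(x,y)\mapsto x\cdot y\cdot N$ has at most one positive eigenvalue. If $A_1,A_2$ are nef and $A_1^3>3A_1^2\cdot A_2$, then $A_1-A_2$ is big. For these facts and for Fujita's vanishing theorem, see \cite{Laz}.

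\item[(A3)]
Let $\alpha$ be a movable class on a projective manifold $Y$. If the maximal destabilizing subsheaf of $T_Y$ has positive $\alpha$-slope, then it is a foliation with algebraic leaves (\cite{CP}).

\item[(A4)]
Let $N$ be a nef $\bQ$-divisor on a smooth projective threefold with $N^2\not\equiv0$. If $V$ is torsion-free of rank $r$ and semistable for $N^2$, then $(c_1(V)^2-2r\ch_2(V))\cdot N\ge0$ (\cite[Theorem 3.2]{La}).

\item[(A5)]
Let $\cG$ be a foliation with reduced singularities on a smooth projective surface $S$. Either $\cG$ is a fibration by rational curves, or $K_\cG$ is pseudo-effective. In the second case let $K_\cG=P+N_\cG$ be the Zariski decomposition. Then $\Supp N_\cG$ contracts to rational singularities on a projective surface. If $P\equiv0$, then $\kappa(K_\cG)=0$. If $P\not\equiv0$ and $\kappa(K_\cG)\le0$, then $\cG$ is birational to a Hilbert modular foliation. See \cite{Br, Br2, Mc2}.

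In the last case $K_S\cdot P>0$. Indeed, the canonical class of the Baily--Borel surface is the sum $L_1+L_2$ of the two automorphic classes, $P$ is the pull-back of $L_1$, and $L_1^2=0<L_1\cdot L_2$.

\item[(A6)]
A projective semi-log canonical variety $F$ is Du Bois. In particular $H^i(F,\bC)\to H^i(F,\cO_F)$ is surjective (\cite{KK}).

\item[(A7)]
Let $\omega$ be an invariant $1$-form on an abelian variety $A$ over $k$, and let $\mathcal L\in k[d/dt]$ annihilate its periods. For a point $a$ of $A$ over a differential extension of $k$, the expression $\mathcal L\int_0^a\omega$ is a rational function over $k$ of the coordinates of $a$ and their derivatives (\cite{Ma}).
\end{itemize}

\section{Proof of Theorem \ref{thm:alpha}}
\label{app:nev}

We use the standard notation $m,N,T$ of Nevanlinna theory (\cite{Hay}). Constants $C$ and implied constants do not depend on the parameter $R$ introduced below.

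\subsection{Families of discs}

After a base change, divisors on $\cX$ span $N^1(X)_\bQ$. After an affine change of $t$, the disc $\Delta=\{|t|<3\}$ lies in $T$.

Take a chart $\{|z_i|<3,\ 1\le i\le n\}$ of the fibre $\cX_0$ at a general point of a component of $\cD$. We may assume that $\Supp\cD=\{z_1=0\}$ in this chart, and that the points with $z_1\ne0$ have trivial stabilizer and lie in the open set of Definition \ref{def:PP}. Let $\varphi(t,z)$ be the solution starting at $z$.

For large $R$ put $z=(\zeta_1/R,\zeta_2,\dots,\zeta_n)$, and regard $\varphi$ as a function of $(t,\zeta)$. For $1\le s\le2$ let
\[
V_s=\{\,1/(s+1)<|\zeta_1|<s,\ \ |\zeta_i|<s\ \ (i\ge2)\,\},
\]
with Lebesgue measure $d\zeta$. By Lemma \ref{lem:avoid}, for almost every $\zeta$ the disc $\gamma_\zeta=\varphi(\cdot,\zeta)$ avoids $\cD$. It is then an orbit of a regular flow on the orbifold.

If $g\ne0$ is meromorphic on the $z$-polydisc, then
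\begin{equation}\label{eq:initial}
\int_{V_2}\bigl|\log|g|\bigr|\,d\zeta=O(\log R).
\end{equation}
To see this, write $g=z_1^ag_1/g_2$ with $g_i$ holomorphic and not divisible by $z_1$. As $R\to\infty$, the rescaled $g_i$ converge to non-zero holomorphic functions.

For a hermitian line bundle $L$ on $\cX$ let
\[
T_L(r,\zeta)=\int_0^r\frac{d\rho}{\rho}\int_{|t|<\rho}\gamma_\zeta^*c_1(L).
\]
For a holomorphic section $\sigma$ of $\gamma_\zeta^*L$ with $\sigma(0)\ne0$, Jensen's formula reads
\begin{equation}\label{eq:jensen}
T_L(r,\zeta)=N(r,\sigma=0)+\log\|\sigma(0)\|-\mean_{|t|=r}\log\|\sigma\| .
\end{equation}
Let $H$ be the pull-back of $\cO(1)$, with the Fubini--Study metric, by a relative projective embedding of the coarse space. Put
\[
A(s)=\log R+\int_{V_s}T_H(s,\zeta)\,d\zeta .
\]
This is non-decreasing in $s$, and it is finite by \eqref{eq:potential} below.

We choose $s$ by Borel's argument. Start from $s=1$, and replace $s$ by $s+2/A(s)$ as long as this more than doubles $A(s)$. The steps add up to at most $4/\log R$, so the process stops. We obtain $s=s(R)$ such that, with $A=A(s)$ and $\delta=1/A$,
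\begin{equation}\label{eq:borel}
s+2\delta\le3/2,\qquad A(s+2\delta)\le2A .
\end{equation}
Define
\[
\langle u\rangle=\frac1\delta\int_s^{s+\delta}\!dr\int_{V_s}\mean_{|t|=r}u(t,\zeta)\,d\zeta,
\qquad
T_R(L)=\frac1\delta\int_s^{s+\delta}\!dr\int_{V_s}T_L(r,\zeta)\,d\zeta .
\]
The total mass $\langle1\rangle$ stays between two positive constants.

A change of metric alters $T_R(L)$ by $O(1)$. If $L$ is relatively ample, then $T_R(L)\ge-C$. Since $aH\pm L$ is relatively ample for large $a$, we get $T_R(L)=O(A)$. Fix an ultrafilter along which $R\to\infty$, and define the linear form
\[
\alpha(L)=\lim T_R(L)/A .
\]
It is non-negative on bundles that are nef on every fibre.

\subsection{Logarithmic derivatives}

Let $\xi_1=z_1\p_{z_1}=\zeta_1\p_{\zeta_1}$, and let $\xi_j=\p_{z_j}$ for $j\ge2$. Let $h_i$ be the affine coordinates of the projective embedding, composed with $\varphi$. Let $\cM$ be the field of meromorphic functions of $(t,z)$ generated by $\bC(T)$, the $h_i$ and the $\xi_jh_i$.

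\begin{lem}\label{lem:char}
For $g\in\cM$ we have $\int_{V_s}T(s+2\delta,g(\cdot,\zeta))\,d\zeta=O(A)$.
\end{lem}

\begin{proof}
Put $r=s+2\delta$. For $g=h_i$ the claim follows from \eqref{eq:initial}, \eqref{eq:jensen} and \eqref{eq:borel}.

Locally in $\zeta$, write $\varphi=[\Phi]$ with $\Phi$ a vector of holomorphic functions without common divisor. For almost every $\zeta$,
\begin{equation}\label{eq:potential}
T_H(r,\zeta)=\mean_{|t|=r}\log\|\Phi(t,\zeta)\|-\log\|\Phi(0,\zeta)\| .
\end{equation}
So the Laplacian of $T_H(r,\cdot)$ dominates $C^{-1}\mean_{|t|=r}\|d_\zeta\varphi\|^2-C$, where the norm is that of Fubini--Study. Test this against a cut-off function that equals $1$ on $V_s$, is supported in $V_{s+2\delta}$, and has second derivatives $O(\delta^{-2})$. We get
\[
\int_{V_s}\mean_{|t|=r}\|d_\zeta\varphi\|^2\,d\zeta\le CA^3 .
\]
By concavity of the logarithm, the same integral of $\log^+\|d_\zeta\varphi\|$ is $O(\log A)$. Now $|\xi_jh_i|\le C(1+\sum_l|h_l|^2)\|d_\zeta\varphi\|$, and the poles of $\xi_jh_i$ are bounded by twice the hyperplane at infinity. This proves the claim for $\xi_jh_i$.

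The claim passes to sums and products. For inverses we use $T(r,1/g)=T(r,g)-\log|g_0|$, where $g_0$ is the leading Laurent coefficient of $g$ at $t=0$. The Taylor coefficients of $h_i$ are restrictions of the rational functions $v^l(h_i)/l!$. So all Laurent coefficients of elements of $\cM$ are meromorphic on the $z$-polydisc, and \eqref{eq:initial} applies to $g_0$.
\end{proof}

\begin{lem}\label{lem:LDL}
Let $g\ne0$ be algebraic over $\cM$. Then $\langle\sum\log^+|\p_tg/g|\rangle=O(\log A)$, where the sum is over the branches of $g$.
\end{lem}

\begin{proof}
We follow the classical argument of Nevanlinna and Ahlfors. Let $P\in\cM[a]$ be the minimal polynomial of $g$. Let $\mu$ be the probability measure on $\bC$ with density proportional to $|a|^{-2}(1+\log^2|a|)^{-2}$. Then $\log|a|$ is $\mu$-integrable, and $\int-\log|a-b|\,d\mu(a)$ is bounded above uniformly in $b$. By the first main theorem, \eqref{eq:initial} and Lemma \ref{lem:char},
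\[
\int_{V_s}\!\int N\bigl(s+2\delta,1/P(a)\bigr)\,d\mu(a)\,d\zeta=O(A).
\]
The number of zeros of $P(a)$ in $|t|<s+\delta$ is at most $C/\delta$ times this counting function. The $\mu$-average of that number is, up to a constant, the integral over the disc of
\[
u=\sum\frac{|\p_tg/g|^2}{(1+\log^2|g|)^2}.
\]
Hence $\langle u\rangle\le CA/\delta^2=CA^3$. The branches of $g$ and of $1/g$ are bounded in terms of the coefficients of their minimal polynomials, so $\langle\sum|\log|g||\rangle=O(A)$. Concavity of the logarithm now gives the lemma.
\end{proof}

\subsection{Distance to the polar divisor}

Cover $\cD$ over $|t|\le2$ by finitely many relatively compact subsets of \'etale charts. On each chart take algebraic coordinates $(t,x_1,\dots,x_n)$ with $f=x_1^{d_1}\cdots x_p^{d_p}$, and put $d_i=0$ for $i>p$. Let $u_i=\log x_i$ for $i\le p$ and $u_i=x_i$ for $i>p$, and let $\theta_i=\p/\p u_i$. Since $\cD$ is invariant,
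\[
v=\p_t+\sum_i\frac{w_i}{f}\,\theta_i
\]
with $w_i$ regular.

The matrix $J=(\xi_j(u_i\circ\varphi))$ is invertible, and its entries are algebraic over $\cM$. It satisfies the variational equation
\[
\p_tJ=QJ,\qquad fQ_{il}=\theta_lw_i-d_lw_i .
\]
Let $\Lambda=1+\max|\p_tg/g|$. Here $g$ runs over the branches of the functions $x_i\circ\varphi$ and of the non-zero minors of $J$, for all the charts.

\begin{lem}\label{lem:pointwise}
On the chosen relatively compact sets, $|f|\Lambda\ge C^{-1}$ almost everywhere.
\end{lem}

\begin{proof}
We have $|w_i|=|f\,\p_tu_i|\le C|f|\Lambda$.

Fix a point $(t,\zeta)$ and apply Gaussian elimination with row pivoting. After a permutation of the rows, $J=LU$ with $L$ unipotent lower triangular, $U$ upper triangular, and $|L_{ij}|\le1$ at this point. The entries of $L$ and the diagonal entries of $U$ are quotients of minors of $J$. In the identity
\[
Q=(\p_tL)L^{-1}+L\,(\p_tU)U^{-1}L^{-1},
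\]
the first term and the diagonal of the triangular matrix $(\p_tU)U^{-1}$ are therefore $O(\Lambda)$. So $Q$ is within $C\Lambda$ of a nilpotent matrix.

Suppose that $|f|\Lambda\to0$ along a sequence. We may assume that the corresponding points converge to some $y\in\cD$ in one chart. Then all $w_i(y)$ vanish, and the matrix $(\theta_lw_i)(y)=\lim fQ$ is nilpotent.

Thus $w=f\p_t+\sum w_i\theta_i$ vanishes at $y$. Its linear part preserves the span of $dt$ and of those $dx_i$ with $i\le p$ and $x_i(y)=0$, and it is nilpotent on this span. Its eigenvalues on the quotient are eigenvalues of $(\theta_lw_i)(y)$. So the linear part is nilpotent, contrary to Proposition \ref{prop:model}(b).
\end{proof}

\subsection{Properties of $\alpha$}

Let $\sigma_\cD$ be the canonical section of $\cO(\cD)$. Lemmas \ref{lem:LDL} and \ref{lem:pointwise} give $\langle-\log\|\sigma_\cD\|\rangle\le C\log A$. The discs avoid $\cD$, and $\|\sigma_\cD\|\le C/R$ at their centres. So \eqref{eq:jensen} yields
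\[
T_R(\cD)\le C\log A-C^{-1}\log R .
\]
On the other hand $\alpha(\cD)\ge0$, because $\cD$ is nef on every fibre. Hence
\[
\alpha(\cD)=0,\qquad\lim\frac{\log R}{A}=0 .
\]
The second equality gives $\alpha(H)\ge1$. Together with \eqref{eq:initial} and \eqref{eq:jensen}, it also gives $\alpha(E)\ge0$ for every effective divisor $E$ on $\cX$. Fibres have degree zero.

If $L$ is numerically trivial on $X$, then $\epsilon H\pm L$ is ample on $X$ for all $\epsilon>0$, so $\alpha(L)=0$. Thus $\alpha$ defines a non-zero class in $N_1(X)_\bR$. An effective divisor on $X$ is numerically equivalent to the average of its Galois conjugates, so $\alpha$ is non-negative on it.

Finally, $\Theta=\xi_1\varphi\wedge\dots\wedge\xi_n\varphi$ is a nowhere vanishing section of $\gamma_\zeta^*(-K_{\cX/T})$, and $\|\Theta(0)\|\ge C^{-1}/R$. By uniqueness of solutions, the map $\zeta\mapsto\varphi(t,\zeta)$ has bounded multiplicity on a set of full measure. So $\int_{V_s}\|\Theta\|^2d\zeta$ is at most a constant times the volume of the fibre $\cX_t$. By \eqref{eq:jensen} and concavity,
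\[
T_R(K_{\cX/T})=\langle\log\|\Theta\|\rangle-\int_{V_s}\log\|\Theta(0)\|\,d\zeta\le C\log R .
\]
Hence $\alpha(K_{\cX/T})\le0$. The canonical class of the orbifold is the pull-back of $K_X$ plus an effective divisor, so $\alpha\cdot K_X\le0$. This proves \eqref{eq:alpha}. \qed

\end{document}
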